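\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[hmargin=2cm,vmargin=3cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\numberwithin{equation}{section}

\def\CC{\mathbb{C}}
\def\PP{\mathbb{P}}
\def\QQ{\mathbb{Q}}
\def\ZZ{\mathbb{Z}}
\def\OO{\mathcal{O}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\id}{id}

\begin{document}

\title[The optimal constant in Langer's inequality]{The optimal constant in Langer's inequality for hyperplane sections of a semistable sheaf}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
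Let $X$ be a smooth complex projective variety of dimension $n\geq 2$, and let $E$ be a slope semistable sheaf on $X$. Langer bounded the instability of the restriction of $E$ to a general hyperplane section by the degree of $X$ times the discriminant of $E$. We show that this bound can be divided by $n^2-1$, and that no larger divisor is possible. For a stable reflexive sheaf of positive discriminant, equality holds exactly when $X$ is a linear space and $E$ is an irreducible homogeneous bundle.

As an application, we strengthen Bogomolov's inequality on $\PP^n$ in all ranks and dimensions. The resulting bound is sharp at every slope in $\frac1n\ZZ$, and it is asymptotically sharp at every rational slope as $n\to\infty$.
\end{abstract}

\maketitle

\section{Introduction}\label{Introduction}

Let $X\subset\PP^N$ be a smooth complex projective variety of dimension $n\geq2$. Let $H$ be the hyperplane class, and put $d:=H^n$. The slope and the discriminant of a torsion-free sheaf $E$ of rank $r$ on $X$ are the numbers
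\[
\mu(E):=\frac{c_1(E)\cdot H^{n-1}}{r},\qquad
\Delta(E):=\left(2rc_2(E)-(r-1)c_1(E)^2\right)\cdot H^{n-2}.
\]
Stability and semistability always refer to this slope. The basic constraint on these numbers was found by Bogomolov \cite{Bog} (see also \cite[Theorem 7.3.1]{HL}).

\begin{thmA}[Bogomolov]
If $E$ is semistable, then $\Delta(E)\geq0$.
\end{thmA}

A semistable sheaf may become unstable on a general hyperplane section. We measure instability by the following number.

\begin{dfn}
Let $E$ be a torsion-free sheaf of rank $r$ on a smooth projective variety in $\PP^N$ of positive dimension. The {\it type} of $E$ is the sequence $a_1\geq\cdots\geq a_r$ in which the slope of each Harder--Narasimhan factor of $E$ is repeated as many times as the rank of that factor. We put
\[
\sigma(E):=\sum_{i<j}(a_i-a_j)^2=r\sum_{i=1}^r\left(a_i-\mu(E)\right)^2 .
\]
\end{dfn}

Thus, $\sigma(E)=0$ exactly when $E$ is semistable. On a line, the type is the usual splitting type. Langer \cite[Theorem 3.1]{La} refined Theorem A by showing that the discriminant controls the instability of a general hyperplane section. Over $\CC$, his result reads as follows.

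\begin{thmB}[Langer]
Let $E$ be a torsion-free sheaf on $X$ of slope $\mu$ and type $(a_1,\ldots,a_r)$, and let $D$ be a general hyperplane section. Then,
\[
\sigma(E|_D)\leq d\,\Delta(E)+2r^2(a_1-\mu)(\mu-a_r).
\]
In particular, $\sigma(E|_D)\leq d\,\Delta(E)$ if $E$ is semistable.
\end{thmB}

Langer proved a version of this inequality in every characteristic, and it is the central step in his proof of the boundedness of semistable sheaves. Unlike the Grauert--M\"ulich theorem \cite[Section 3.1]{HL}, which bounds the consecutive gaps in the type of $E|_D$, it estimates the whole type with a constant independent of the rank.

For the tangent bundle $T$ of $\PP^n$, we have $T|_D=T_D\oplus\OO_D(1)$, so that
\begin{equation}\label{tangent}
\sigma(T|_D)=\frac1{n-1},\qquad \Delta(T)=n+1 .
\end{equation}
Here, the two sides of Theorem B differ by the factor $n^2-1$. This raises the problem of finding the best constant in Theorem B, which to our knowledge has not been determined even for $\PP^2$. Our first theorem shows that the example (\ref{tangent}) is extremal.

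\begin{thm}\label{main0}
Let $E$ be a torsion-free sheaf on $X$, and let $D$ be a general hyperplane section. Then,
\begin{equation}\label{general}
\sigma(E|_D)\leq \sigma(E)+\frac{d\,\Delta(E)+\sigma(E)}{n^2-1}.
\end{equation}
In particular, if $E$ is semistable, then
\begin{equation}\label{sharp}
\sigma(E|_D)\leq \frac{d\,\Delta(E)}{n^2-1}.
\end{equation}
\end{thm}

We always have $\sigma(E)\leq r^2(a_1-\mu)(\mu-a_r)$, and Theorem A and Lemma \ref{filtration} below give $d\,\Delta(E)+\sigma(E)\geq0$. Hence, (\ref{general}) implies Theorem B. By (\ref{tangent}), the constant $1/(n^2-1)$ is optimal for every $n$.

We also determine the stable reflexive sheaves for which (\ref{sharp}) is an equality. For a partition $\lambda=(\lambda_1\geq\cdots\geq\lambda_n\geq0)$, let $S_\lambda$ be the corresponding Schur functor. The bundles $S_\lambda T\otimes\OO(m)$ are the irreducible homogeneous bundles on $\PP^n$, and they are stable by a theorem of Ramanan \cite{Ra}.

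\begin{thm}\label{main1}
Let $E$ be a stable reflexive sheaf on $X$ with $\Delta(E)>0$. Then, equality holds in (\ref{sharp}) if and only if $X$ is a linear subspace $\PP^n\subset\PP^N$ and $E\cong S_\lambda T\otimes\OO(m)$ for a partition $\lambda$ and an integer $m$.
\end{thm}

When Theorem \ref{main0} is applied repeatedly, the constants telescope. We obtain a quantity which does not increase when we pass to general linear sections.

\begin{thm}\label{main2}
Let $E$ be a torsion-free sheaf on $X$, and let $Y$ be a general linear section of $X$ of dimension $k$, where $1\leq k<n$. Then,
\[
\frac{k}{k+1}\left(d\,\Delta(E)+\sigma(E|_Y)\right)\leq\frac{n}{n+1}\left(d\,\Delta(E)+\sigma(E)\right).
\]
In particular, if $E$ is a semistable sheaf on $\PP^n$ with generic splitting type $(b_1,\ldots,b_r)$, then
\begin{equation}\label{lines}
\sum_{i<j}(b_i-b_j)^2\leq\frac{n-1}{n+1}\,\Delta(E).
\end{equation}
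\end{thm}

This bears on the problem of finding the sharp form of Theorem A on a projective space. For $\mu\in\QQ$, let
\[
\delta_n(\mu):=\inf\left\{\frac{\Delta(E)}{(\rk E)^2}\ \bigg|\ E\text{ is a semistable sheaf on $\PP^n$ of slope }\mu\right\}.
\]
Line bundles show that $\delta_n$ vanishes on $\ZZ$. Dr\'ezet and Le Potier \cite{DL} classified the Chern classes of semistable sheaves on $\PP^2$, and this determines $\delta_2$. On $\PP^3$, Li \cite{Li} improved Theorem A, and Schmidt \cite{Sc} classified the Chern characters of semistable sheaves of rank at most four. From Theorems \ref{main1} and \ref{main2}, we deduce the following result in all ranks and dimensions.

\begin{thm}\label{main3}
Let $\mu$ be a rational number with denominator $b\geq2$, and let $t$ be its fractional part.
\begin{enumerate}
\item For every $n\geq2$, we have
\[
\delta_n(\mu)\geq\frac{n+1}{n-1}\,t(1-t).
\]
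\item If $b$ divides $n$, then equality holds in (1). The only stable reflexive sheaf of slope $\mu$ attaining this value is a twist of $\bigwedge^{nt}T$.
\item If $b\leq n$ and $m:=b\lfloor n/b\rfloor$, then $\delta_n(\mu)\leq\frac{m+1}{m-1}\,t(1-t)$. Consequently, for fixed $\mu$,
\[
\delta_n(\mu)=\left(1+\frac2n+O\!\left(\frac1{n^2}\right)\right)t(1-t)\qquad(n\to\infty).
\]
\end{enumerate}
\end{thm}

\begin{rmk}
We do not determine the exact value of $\delta_n(\mu)$ when $b$ does not divide $n$. Moreover, our proofs are analytic, and they leave open the best constant in Langer's inequality in positive characteristic.
\end{rmk}

Langer's proof of Theorem B uses one pencil of hyperplane sections. We instead average the curvature of a Hermitian--Einstein metric over all hyperplane sections. The ingredients are L\"ubke's expression of the discriminant as a curvature integral \cite{Lu}, the lower bound of Atiyah and Bott for the Yang--Mills energy \cite{AB} (see \cite{DW} for its form on surfaces), and a Crofton formula. Averaging over linear subspaces was used in a similar way by Croke \cite{Cr} to bound the energy of maps from projective spaces.

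Section \ref{Preliminaries} collects the facts on types, Hermitian--Einstein metrics, and integral geometry that we need. In Section \ref{Energy}, we introduce the energy of a hyperplane section, compare it with $\sigma(E|_D)$, and compute its mean value. The four theorems above are proved in Section \ref{Proofs}.

\section{Preliminaries}\label{Preliminaries}

This section fixes notation and records three standard tools.

\subsection{Types and filtrations}

Our reference for semistable sheaves is \cite{HL}. Let $E$ be a torsion-free sheaf on $X$. For a general hyperplane section $D$, the sheaf $E|_D$ is torsion-free of slope $\mu(E)$, and its type does not depend on $D$. If $n\geq3$, then $\Delta(E|_D)=\Delta(E)$. The sheaf $E$ is locally free outside a closed subset of codimension at least two, and of codimension at least three if $E$ is reflexive. Since $E^{**}/E$ is supported in codimension at least two, we have
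\begin{equation}\label{doubledual}
\Delta(E^{**})\leq\Delta(E),\qquad \sigma(E^{**}|_D)=\sigma(E|_D).
\end{equation}

\begin{lem}\label{filtration}
Let $Y\subset\PP^N$ be a smooth projective variety of degree $d$ and dimension $m\geq1$. Let $E$ be a torsion-free sheaf on $Y$ of rank $r$ and slope $\mu$. Assume that $E$ has a filtration with torsion-free quotients $E_1,\ldots,E_l$ of ranks $r_1,\ldots,r_l$, and put $s:=\sum_j r_j(\mu(E_j)-\mu)^2$. Then,
\begin{equation}\label{sigmafilt}
\frac{\sigma(E)}{r}\leq s+\sum_j\frac{\sigma(E_j)}{r_j}.
\end{equation}
If $m\geq2$, then we also have
\begin{equation}\label{deltafilt}
\sum_j\frac{d\,\Delta(E_j)}{r_j}\leq\frac{d\,\Delta(E)}{r}+s.
\end{equation}
\end{lem}

\begin{proof}
Let $(a_i)$ be the type of $E$, and let $a'_1\geq\cdots\geq a'_r$ be the union of the types of the $E_j$. A subsheaf of $E$ of rank $p$ has an induced filtration whose quotients are subsheaves of the $E_j$, so its degree is at most $a'_1+\cdots+a'_p$. Applying this to the Harder--Narasimhan filtration of $E$, we get
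\[
a_1+\cdots+a_p\leq a'_1+\cdots+a'_p
\]
whenever $p$ is the rank of one of its terms. Between two such ranks, the left side is linear in $p$ and the right side is concave. Thus, the inequality holds for all $p$, with equality for $p=r$. By Karamata's inequality, $\sum(a_i-\mu)^2\leq\sum(a'_i-\mu)^2$. This is (\ref{sigmafilt}).

Put $\xi_j:=c_1(E_j)/r_j-c_1(E)/r$. Since $\Delta(E)/r=(c_1(E)^2/r-2\ch_2(E))\cdot H^{m-2}$ and $\ch_2$ is additive, we have
\[
\sum_j\frac{\Delta(E_j)}{r_j}-\frac{\Delta(E)}{r}=\sum_j r_j\,\xi_j^2\cdot H^{m-2}.
\]
The Hodge index theorem gives $d\,(\xi_j^2\cdot H^{m-2})\leq(\xi_j\cdot H^{m-1})^2=(\mu(E_j)-\mu)^2$, and (\ref{deltafilt}) follows.
\end{proof}

\subsection{Hermitian--Einstein metrics}\label{HE}

We use \cite{Ko} for the differential geometry of vector bundles. Let $\omega$ be the Fubini--Study form on $\PP^N$, normalized so that it represents $H$. We use the same letter for its restrictions to subvarieties.

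Let $E$ be a reflexive sheaf of rank $r$ on $X$, and let $U$ be the open set on which $E$ is locally free. A smooth Hermitian metric on $E|_U$ is called an {\it admissible Hermitian--Einstein metric} if its curvature $F$ is square integrable on $U$, and the contraction of $F$ with $\omega$ is a constant multiple of the identity. The following extension of the theorem of Donaldson \cite{Do} and Uhlenbeck--Yau \cite{UY} is due to Bando and Siu.

\begin{thm}\cite[Theorem 3]{BS}\label{BandoSiu}
Every stable reflexive sheaf on $X$ has an admissible Hermitian--Einstein metric with respect to $\omega$.
\end{thm}

Given such a metric, let $\Theta$ be the trace-free part of $\frac{i}{2\pi}F$. At a point $x\in U$, choose coordinates in which $\omega=i\sum_a dz_a\wedge d\bar z_a$, and write
\[
\Theta=i\sum_{a,b}\Theta_{ab}\,dz_a\wedge d\bar z_b,\qquad \Theta_{ab}\in\End(E_x).
\]
Then, $\Theta_{ab}^*=\Theta_{ba}$, and the Hermitian--Einstein condition gives
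\begin{equation}\label{primitive}
\sum_a\Theta_{aa}=0.
\end{equation}
We put $|A|^2:=\tr(AA^*)$ for $A\in\End(E_x)$, and $|\Theta|^2:=\sum_{a,b}|\Theta_{ab}|^2$. By (\ref{primitive}),
\begin{equation}\label{pointwise}
\tr(\Theta\wedge\Theta)\wedge\omega^{n-2}
=\frac{\sum_{a,b}\tr(\Theta_{aa}\Theta_{bb}-\Theta_{ab}\Theta_{ba})}{n(n-1)}\,\omega^n
=-\frac{|\Theta|^2}{n(n-1)}\,\omega^n.
\end{equation}

Let $G$ be a holomorphic subbundle of the restriction of $E$ to a complex submanifold of $U$, and let $\pi_G$ be the orthogonal projection onto $G$. By the Gauss--Codazzi formula, the first Chern forms of the induced metrics satisfy
\begin{equation}\label{Gauss}
c_1(G)-\frac{\rk G}{r}\,c_1(E)=\tr(\pi_G\Theta)-\beta_G .
\end{equation}
Here, $\beta_G$ is a semipositive $(1,1)$-form built from the second fundamental form of $G$. It vanishes identically if and only if $\pi_G$ is parallel.

\subsection{A Crofton formula}

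Let $Y\subset\PP^N$ be a smooth projective variety of dimension $m$, and let $1\leq k\leq m$. Let $\mathbb{G}$ be the Grassmannian of linear subspaces of $\PP^N$ of codimension $m-k$, and let $dL$ be its $U(N+1)$-invariant probability measure. For a function $\varphi$ on the Grassmann bundle of $k$-planes in $TY$, let $\overline\varphi(x)$ be the mean of $\varphi$ over the fiber at $x$ for the unitarily invariant probability measure.

The next lemma is a standard fact of integral geometry (compare \cite{Ho}). We include a proof because our integrands depend on the tangent plane.

\begin{lem}\label{Crofton}
If $\varphi$ is measurable and is either non-negative or integrable, then
\begin{equation}\label{Crofton1}
\int_{\mathbb{G}}\left(\int_{Y\cap L}\varphi\left(x,T_x(Y\cap L)\right)\omega^k\right)dL=\int_Y\overline\varphi\,\omega^m .
\end{equation}
If $\alpha$ is an integrable $(k,k)$-form on $Y$, or if $k=1$ and $\alpha$ is a measurable semipositive $(1,1)$-form, then
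\begin{equation}\label{Crofton2}
\int_{\mathbb{G}}\left(\int_{Y\cap L}\alpha\right)dL=\int_Y\alpha\wedge\omega^{m-k}.
\end{equation}
\end{lem}

\begin{proof}
Let $I$ be the manifold of pairs $(x,L)$ such that $L$ meets $Y$ transversally at $x$, with projections $p:I\to Y$ and $q:I\to\mathbb{G}$. Let $\Omega$ be the volume form which defines $dL$. By Fubini's theorem for $q$, the left side of (\ref{Crofton1}) is the integral of $\varphi$ over $I$ against $p^*\omega^k\wedge q^*\Omega$.

Dividing this form by $p^*\omega^m$, we obtain a measure $\nu_x$ on each fiber $p^{-1}(x)$. This fiber, and the tangent spaces of $I$ along it, viewed inside $T_x\PP^N\times T_L\mathbb{G}$, depend only on the pair $(x,T_xY)$. Hence, so does $\nu_x$. The group $U(N+1)$ preserves $\omega$ and $\Omega$, and it acts transitively on the pairs consisting of a point of $\PP^N$ and an $m$-plane in its tangent space. Therefore, the total mass $c$ of $\nu_x$ does not depend on $x$. The stabilizer of $(x,T_xY)$ acts on $T_xY$ through the full unitary group, so the image of $\nu_x$ under $L\mapsto T_x(Y\cap L)$ is $c$ times the invariant probability measure. This proves (\ref{Crofton1}) up to the factor $c$. Taking $\varphi=1$ gives $c=1$, since $Y$ and $Y\cap L$ have the same degree.

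For (\ref{Crofton2}), define $\varphi$ by $\alpha|_P=\varphi(x,P)\,\omega^k|_P$ for each $k$-plane $P\subset T_xY$. Both $\overline\varphi(x)$ and $(\alpha\wedge\omega^{m-k})/\omega^m$ are $U(m)$-invariant linear functionals of $\alpha(x)$. Such a functional is unique up to a scalar, because $\bigwedge^k\CC^m$ is irreducible. The two functionals agree at $\omega^k$, so they are equal.
\end{proof}

\section{Energy of a hyperplane section}\label{Energy}

In this section, $E$ is a reflexive sheaf on $X$ of rank $r$ and slope $\mu$ with an admissible Hermitian--Einstein metric, and we keep the notation of Section \ref{HE}. We attach to each hyperplane section $D$ a number which bounds $\sigma(E|_D)$ from above, and we show that its mean value is the right side of (\ref{sharp}).

First, we check that L\"ubke's formula \cite{Lu} is not affected by the singularities of $E$.

\begin{lem}\label{Luebke}
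We have
\[
\Delta(E)=\frac{r}{n(n-1)}\int_U|\Theta|^2\,\omega^n .
\]
\end{lem}

\begin{proof}
The set $X\setminus U$ has codimension at least three. Thus, for almost every linear subspace $L$ of codimension $n-2$, the intersection $X\cap L$ is a smooth compact surface contained in $U$. Chern--Weil theory on this surface gives
\[
\Delta(E)=\int_{X\cap L}\left(c_1(E)^2-2r\ch_2(E)\right)=-r\int_{X\cap L}\tr(\Theta\wedge\Theta).
\]
The form $\tr(\Theta\wedge\Theta)$ is integrable on $X$ by admissibility. We average over $L$, and apply (\ref{Crofton2}) and (\ref{pointwise}).
\end{proof}

For a tangent vector $v=(v_a)$ at a point $x\in U$, put
\[
\Theta(v):=\sum_{a,b}\Theta_{ab}\,v_a\bar v_b .
\]
This is a trace-free Hermitian endomorphism of $E_x$. Let $D$ be a hyperplane section which is smooth at $x$, and let $v$ be a vector normal to $D$ in $X$ at $x$ with $\sum_a|v_a|^2=1$. We define
\[
K_D(x):=-\frac{1}{n-1}\,\Theta(v).
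\]
If the coordinates are chosen so that $v=\partial/\partial z_n$, then (\ref{primitive}) gives $(n-1)K_D=\sum_{a<n}\Theta_{aa}$. Therefore,
\begin{equation}\label{restriction}
\Theta\wedge\omega^{n-2}=K_D\,\omega^{n-1}\qquad\text{on } D .
\end{equation}

\begin{dfn}
The {\it energy} of a smooth hyperplane section $D$ is
\[
\mathcal{E}(D):=rd\int_{D\cap U}|K_D|^2\,\omega^{n-1}.
\]
\end{dfn}

\begin{prop}\label{mean}
The mean of $\mathcal{E}(D)$ over all hyperplanes equals $d\,\Delta(E)/(n^2-1)$.
\end{prop}

\begin{proof}
The mean of $v_a\bar v_b\bar v_cv_e$ over the unit sphere of $\CC^n$ is $(\delta_{ab}\delta_{ce}+\delta_{ac}\delta_{be})/(n(n+1))$. Hence, by (\ref{primitive}), the mean of $|\Theta(v)|^2$ is
\[
\frac{\left|\sum_a\Theta_{aa}\right|^2+|\Theta|^2}{n(n+1)}=\frac{|\Theta|^2}{n(n+1)} .
\]
By (\ref{Crofton1}) with $k=n-1$, the mean of $\mathcal{E}(D)$ is
\[
\frac{rd}{(n-1)^2\,n(n+1)}\int_U|\Theta|^2\,\omega^n .
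\]
Now, we apply Lemma \ref{Luebke}.
\end{proof}

The next proposition is the Atiyah--Bott inequality \cite{AB} in the form that we need. We reduce it to curves, where no singularities appear.

\begin{prop}\label{lower}
The following statements hold for almost every hyperplane section $D$.
\begin{enumerate}
\item We have $\sigma(E|_D)\leq\mathcal{E}(D)$.
\item If $\sigma(E|_D)=\mathcal{E}(D)$, then $K_D$ is parallel on $D\cap U$.
\item If $E$ is locally free and $K_D$ is parallel, then $\sigma(E|_D)=\mathcal{E}(D)$.
\end{enumerate}
\end{prop}

\begin{proof}
We may assume that $D$ is smooth, that $E|_D$ is torsion-free, and that $D\setminus U$ has codimension at least two in $D$. By (\ref{Crofton1}), we may also assume that $|\Theta|^2$ is integrable on $D$.

Let $G\subset E|_D$ be a saturated subsheaf, and put $e(G):=\deg G-\mu\rk G$. There is an open set $D'\subset D\cap U$, whose complement has codimension at least two in $D$, on which $G$ is a subbundle. Almost every one-dimensional linear section $C$ of $D$ is a smooth compact curve contained in $D'$. (If $n=2$, then $C=D$.) For such a curve, (\ref{Gauss}) gives
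\[
e(G)=\int_C\left(\tr(\pi_G\Theta)-\beta_G\right).
\]
The form $\tr(\pi_G\Theta)$ is integrable on $D$, and $\beta_G$ is semipositive. Thus, we can average over $C$ by (\ref{Crofton2}). With (\ref{restriction}), we obtain
\begin{equation}\label{degree}
e(G)=\int_D\tr(\pi_GK_D)\,\omega^{n-1}-\int_D\beta_G\wedge\omega^{n-2}.
\end{equation}

Let $0=G_0\subset G_1\subset\cdots\subset G_l=E|_D$ be the Harder--Narasimhan filtration, and let $\mu_1>\cdots>\mu_l$ be the slopes of its factors. On the open set where all the $G_j$ are subbundles, we define
\[
P:=\sum_{j=1}^l(\mu_j-\mu)(\pi_{G_j}-\pi_{G_{j-1}})=(\mu_l-\mu)\id+\sum_{j<l}(\mu_j-\mu_{j+1})\,\pi_{G_j}.
\]
Then, $|P|^2=\sigma(E|_D)/r$ at every point. Since $e(G_0)=e(G_l)=0$, summation by parts gives
\[
\frac{\sigma(E|_D)}{r}=\sum_{j=1}^l(\mu_j-\mu)\left(e(G_j)-e(G_{j-1})\right)=\sum_{j<l}(\mu_j-\mu_{j+1})\,e(G_j).
\]
Since $\tr K_D=0$, the formula (\ref{degree}) turns this into
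\[
\int_D\tr(PK_D)\,\omega^{n-1}=\frac{\sigma(E|_D)}{r}+B,\qquad
B:=\sum_{j<l}(\mu_j-\mu_{j+1})\int_D\beta_{G_j}\wedge\omega^{n-2}\geq0 .
\]
We expand $|K_D-P/d|^2$ and use $\int_D\omega^{n-1}=d$. The result is
\begin{equation}\label{identity}
\frac{\mathcal{E}(D)-\sigma(E|_D)}{r}=d\int_D\left|K_D-\frac{P}{d}\right|^2\omega^{n-1}+2B .
\end{equation}
This proves (1).

If the left side of (\ref{identity}) is zero, then every $\beta_{G_j}$ vanishes, so $P$ is parallel. Moreover, $K_D=P/d$ on a dense open set. By continuity, $K_D$ is parallel on $D\cap U$. This proves (2).

Under the assumptions of (3), the eigenvalues $\kappa$ of $K_D$ are constant, and $E|_D$ is the holomorphic direct sum of the parallel eigenbundles $G_\kappa$. By (\ref{degree}), the slope of $G_\kappa$ is $\mu+d\kappa$. The type of a direct sum is the union of the types of the summands. Hence, by convexity,
\[
\sigma(E|_D)\geq r\sum_\kappa(\rk G_\kappa)\,d^2\kappa^2=\mathcal{E}(D).
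\]
Together with (1), this proves (3).
\end{proof}

\section{Proofs}\label{Proofs}

We begin with the two inequalities, Theorems \ref{main0} and \ref{main2}.

\begin{proof}[Proof of Theorem \ref{main0}]
First, assume that $E$ is stable. By (\ref{doubledual}), we may assume that $E$ is reflexive, and then Theorem \ref{BandoSiu} provides an admissible Hermitian--Einstein metric. The number $\sigma(E|_D)$ is the same for almost all $D$. Thus, averaging Proposition \ref{lower} (1) over $D$ and using Proposition \ref{mean}, we obtain (\ref{sharp}).

For an arbitrary $E$, we refine the Harder--Narasimhan filtration to a filtration with stable torsion-free quotients $E_j$ of ranks $r_j$. In the notation of Lemma \ref{filtration}, we have $s=\sigma(E)/r$. For a general $D$, this filtration restricts to a filtration of $E|_D$ with torsion-free quotients $E_j|_D$, and the number $s$ is unchanged. We apply (\ref{sigmafilt}) on $D$, then (\ref{sharp}) to each $E_j$, and finally (\ref{deltafilt}) on $X$. This gives
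\[
\frac{\sigma(E|_D)}{r}\leq s+\sum_j\frac{\sigma(E_j|_D)}{r_j}
\leq s+\frac1{n^2-1}\sum_j\frac{d\,\Delta(E_j)}{r_j}
\leq s+\frac1{n^2-1}\left(\frac{d\,\Delta(E)}{r}+s\right),
\]
which is (\ref{general}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Let $X=Y_n\supset Y_{n-1}\supset\cdots\supset Y_1$ be a general flag of linear sections, and put
\[
\Phi_j:=\frac{j}{j+1}\left(d\,\Delta(E)+\sigma(E|_{Y_j})\right).
\]
For $j\geq2$, the variety $Y_j$ is smooth of degree $d$, and $\Delta(E|_{Y_j})=\Delta(E)$. Theorem \ref{main0} on $Y_j$ says that
\[
d\,\Delta(E)+\sigma(E|_{Y_{j-1}})\leq\frac{j^2}{j^2-1}\left(d\,\Delta(E)+\sigma(E|_{Y_j})\right).
\]
Multiplying by $(j-1)/j$, we get
\begin{equation}\label{chain}
\Phi_1\leq\Phi_2\leq\cdots\leq\Phi_n .
\end{equation}
This is the first assertion. The inequality (\ref{lines}) is the case $k=d=1$ and $\sigma(E)=0$.
\end{proof}

The description of the equality case rests on two lemmas.

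\begin{lem}\label{rigidity}
Let $E$ be as in Section \ref{Energy}, with $\Delta(E)>0$. Assume that $K_D$ is parallel on $D\cap U$ for almost every $D$. Then, $\Theta$ is parallel on $U$, and $X$ is a linear subspace of $\PP^N$.
\end{lem}

\begin{proof}
Consider the manifold of pairs consisting of a point $x\in U$ and a hyperplane which meets $X$ transversally at $x$. Its projection to the space of hyperplanes is open, so the pairs whose hyperplane satisfies the assumption are dense. The covariant derivative of $K_D$ at $x$ depends continuously on the pair. Hence, it vanishes for every pair.

Fix $x\in U$. After a unitary change of coordinates and a scaling, we have affine coordinates $(z,w)\in\CC^n\times\CC^{N-n}$ centered at $x$ such that, near $x$, the variety $X$ and its K\"ahler form are given by
\[
w=\tfrac12Q(z,z)+O(|z|^3),\qquad \omega=i\sum_a dz_a\wedge d\bar z_a+O(|z|^2).
\]
Here, the symmetric bilinear map $Q$ is the second fundamental form of $X$ at $x$.

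Let $\xi\in\CC^n$ be non-zero, let $\eta$ be a linear form on $\CC^{N-n}$, and let $D$ be cut out by $\sum_a\xi_az_a+\eta(w)=0$. We regard $q:=\eta\circ Q$ as a symmetric matrix. The differential of the equation of $D$ on $X$ is a holomorphic vector $\xi(z)=\xi+qz+O(|z|^2)$, and a unit normal vector of $D$ is $\overline{\xi(z)}/|\xi(z)|+O(|z|^2)$. Thus, on $D$,
\[
-(n-1)K_D=\frac{\sum_{a,b}\Theta_{ab}\,\overline{\xi_a(z)}\,\xi_b(z)}{|\xi(z)|^2}+O(|z|^2).
\]
Let $u$ be a vector of type $(1,0)$ with $\sum_a\xi_au_a=0$, and differentiate covariantly along $u$ at $x$. Writing $\Theta_{ab;c}$ for the covariant derivative in the direction $\partial/\partial z_c$, we obtain
\begin{equation}\label{derivative}
\sum_{a,b,c}\Theta_{ab;c}\,u_c\bar\xi_a\xi_b+\sum_{a,b}\Theta_{ab}\,\bar\xi_a(qu)_b
-\frac{\sum_a\bar\xi_a(qu)_a}{|\xi|^2}\sum_{a,b}\Theta_{ab}\,\bar\xi_a\xi_b=0 .
\end{equation}

Put $S(u,v,\bar y):=\sum\Theta_{ab;c}\,u_cv_a\bar y_b$. By the Bianchi identity, $S$ is symmetric in $u$ and $v$. Taking $\eta=0$ and $\xi=\bar v$ in (\ref{derivative}), we see that $S(u,v,\bar v)=0$ whenever $u$ and $v$ are orthogonal. On the other hand, differentiating (\ref{primitive}) gives $\sum_jS(u,v_j,\bar v_j)=0$ for every orthonormal basis $v_1,\ldots,v_n$. Choosing $v_1$ proportional to $u$, we get $S(u,u,\bar u)=0$ for all $u$. In this polynomial identity, $u$ and $\bar u$ may be treated as independent variables, so the symmetry of $S$ implies that $S=0$. By taking adjoints, the derivatives of $\Theta$ of type $(0,1)$ vanish as well. Therefore, $\Theta$ is parallel. Since $U$ is connected and $\Delta(E)>0$, Lemma \ref{Luebke} shows that $\Theta$ vanishes nowhere.

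Now, let $\eta$ be arbitrary. For a skew-symmetric matrix $J$, we may take $u=J\xi$ in (\ref{derivative}). This gives the identity
\[
|\xi|^2\sum_{a,b}\Theta_{ab}\,\bar\xi_a(qJ\xi)_b=\left(\sum_a\bar\xi_a(qJ\xi)_a\right)\left(\sum_{a,b}\Theta_{ab}\,\bar\xi_a\xi_b\right)
\]
between matrices of polynomials in the $2n$ variables $\xi_a,\bar\xi_a$. Since $n\geq2$, the polynomial $|\xi|^2=\sum_a\bar\xi_a\xi_a$ is irreducible. Some matrix entry of the last factor is a non-zero bilinear form. Its trace is zero by (\ref{primitive}), so it is not a multiple of $|\xi|^2$. Hence, $|\xi|^2$ divides $\sum_a\bar\xi_a(qJ\xi)_a$, which means that $qJ$ is a scalar matrix. The product of a symmetric and a skew-symmetric matrix has trace zero, so $qJ=0$. As $J$ and $\eta$ are arbitrary, we conclude that $Q=0$.

Thus, the second fundamental form of $X$ vanishes on $U$. The Gauss map of $X$ is then constant, and $X$ is linear.
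\end{proof}

The second lemma is a form of the classical fact that a connection with parallel curvature on a symmetric space is locally homogeneous.

\begin{lem}\label{homogeneous}
Let $E$ be a stable reflexive sheaf on $\PP^n$ with an admissible Hermitian--Einstein metric. If $\Theta$ is parallel on $U$, then $E\cong S_\lambda T\otimes\OO(m)$ for a partition $\lambda$ and an integer $m$.
\end{lem}

\begin{proof}
We view the curvature of the Fubini--Study metric as a map $R:T\otimes\overline T\to\End(T)$. When $T\otimes\overline T$ is identified with $\End(T)$ by the metric, this map is a non-zero multiple of $A\mapsto A+(\tr A)\id$. Hence, it is a parallel isomorphism. Let $F^0:T\otimes\overline T\to\End(E)$ be the trace-free part of $F$, and put
\[
\rho:=F^0\circ R^{-1}:\End(T)\to\End(E).
\]
The map $\rho$ is parallel on $U$, and $\rho(\id)=0$ by (\ref{primitive}). A parallel section is annihilated by the curvature. Therefore,
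\[
[F^0(\tau),\rho(A)]=\rho([R(\tau),A])\qquad\left(\tau\in T\otimes\overline T,\ A\in\End(T)\right).
\]
This says that $\rho$ makes each fiber of $E|_U$ a representation of the Lie algebra $\mathfrak{sl}(T)$.

Choose $\lambda$ so that $V:=S_\lambda T$ occurs in this representation at one point. Let $M\subset\Hom(V,E)|_U$ consist of the $\mathfrak{sl}(T)$-equivariant maps. It is a non-zero parallel subbundle. Up to scalars, the curvatures of $E$ and of $V$ at $\tau$ are both given by the action of the trace-free part of $R(\tau)$. Hence, the curvature of $M$ is scalar, and $\End(M)$ is flat. The open set $U$ is simply connected, since its complement in $\PP^n$ has codimension at least two. So, an orthogonal projection of rank one in a fiber of $M$ extends to a parallel one. Its image is a parallel line subbundle $\mathcal{L}\subset M$.

Parallel endomorphisms are holomorphic, and holomorphic endomorphisms of a reflexive sheaf extend across a closed analytic subset of codimension at least two. Thus, the orthogonal projection of $\Hom(V,E)|_U$ onto $\mathcal{L}$ extends to $\PP^n$. Its image is reflexive of rank one, so $\mathcal{L}\cong\OO(m)|_U$ for some $m$. The evaluation map $V\otimes\mathcal{L}\to E|_U$ is parallel, and it is injective on fibers because $V$ is irreducible. The orthogonal projection onto its image extends to a non-zero idempotent endomorphism of $E$. Since $E$ is stable, this endomorphism is the identity. Therefore, the reflexive sheaves $V\otimes\OO(m)$ and $E$ are isomorphic on $U$, and hence on $\PP^n$.
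\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Suppose that equality holds in (\ref{sharp}), and give $E$ the metric of Theorem \ref{BandoSiu}. By Propositions \ref{mean} and \ref{lower} (1), the function $\mathcal{E}(D)-\sigma(E|_D)$ is almost everywhere non-negative and has mean zero. So, it vanishes almost everywhere. By Proposition \ref{lower} (2), $K_D$ is parallel for almost every $D$. Lemmas \ref{rigidity} and \ref{homogeneous} now show that $X$ and $E$ have the stated form.

For the converse, let $E=S_\lambda T\otimes\OO(m)$ on a linear space $X=\PP^n$. The Fubini--Study metric induces a Hermitian--Einstein metric on $E$ with parallel curvature. A hyperplane $D$ is totally geodesic, so its normal line is parallel along $D$. Hence, $K_D$ is parallel. By Propositions \ref{lower} (3) and \ref{mean}, equality holds in (\ref{sharp}).
\end{proof}

It remains to treat the function $\delta_n$.

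\begin{proof}[Proof of Theorem \ref{main3}]
(1) After twisting by a line bundle, we may assume that $\mu=t$. Let $E$ be semistable of rank $r$ and slope $t$, with generic splitting type $(b_1,\ldots,b_r)$. The $b_i$ are integers, so $b_i^2\geq b_i$. Hence,
\begin{equation}\label{integers}
\sum_{i<j}(b_i-b_j)^2=r\sum_ib_i^2-r^2t^2\geq r^2\,t(1-t),
\end{equation}
with equality if and only if every $b_i$ is $0$ or $1$. The assertion follows from (\ref{lines}).

(2) Put $k:=nt$, so that $0<k<n$. The stable bundle $W:=\bigwedge^k(T(-1))$ has rank $\binom nk$ and slope $t$. Let $x_1,\ldots,x_n$ be the Chern roots of $T$, shifted so that their sum is zero. Then, $\Delta(T)/n=-\sum_i x_i^2\cdot H^{n-2}$. The shifted Chern roots of $W$ are the sums of $k$ distinct $x_i$, and the sum of their squares is $\binom{n-2}{k-1}\sum_ix_i^2$. By (\ref{tangent}), we get
\[
\frac{\Delta(W)}{(\rk W)^2}=\binom{n-2}{k-1}\binom{n}{k}^{-1}\frac{n+1}{n}=\frac{n+1}{n-1}\,t(1-t).
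\]
So, equality holds in (1).

Let $E$ be any stable reflexive sheaf of slope $t$ attaining this value. Then, $\Delta(E)>0$, and (\ref{integers}) and all the inequalities in (\ref{chain}) are equalities. The equality $\Phi_{n-1}=\Phi_n$ is the equality in (\ref{sharp}). By Theorem \ref{main1}, $E$ is a twist of $S_\lambda(T(-1))$ for some $\lambda$. The restriction of $S_\lambda(T(-1))$ to a line is $S_\lambda(\OO(1)\oplus\OO^{n-1})$, which has $\OO(\lambda_1)$ and $\OO(\lambda_n)$ among its summands. Hence, the equality in (\ref{integers}) forces $\lambda_1-\lambda_n\leq1$. This means that $E$ is a twist of an exterior power of $T$, and comparing slopes gives $E\cong W$.

(3) We have $2\leq m\leq n$ and $b\mid m$. Let $W$ be the bundle of slope $t$ on $\PP^m$ constructed in (2). Pull it back by a linear projection $\PP^n\dashrightarrow\PP^m$, and let $E$ be the reflexive extension of the pull-back to $\PP^n$. A general linear subspace of dimension $m$ is disjoint from the center of the projection, and the restriction of $E$ to it is isomorphic to $W$. Thus, $E$ has the same rank, slope, and discriminant as $W$. A subsheaf of $E$ of slope greater than $t$ would restrict to such a subsheaf of $W$, so $E$ is semistable. This proves the upper bound. The asymptotic formula follows from it and from (1), because $n-b<m\leq n$.
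\end{proof}

\end{document}
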